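# The generic surfaces in $\mathcal H^{\rm hyp}(4)$: a complete classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a translation surface in $\mathcal H^{\rm hyp}(4)$ has dense $\mathrm{GL}_2^+(\mathbb R)$-orbit unless it covers a torus or lies in the orbit of the double regular heptagon or of the regular 12-gon. In particular we prove a conjecture of Bainbridge and Möller. More generally, for every $g\ge3$, a Veech surface in $\mathcal H^{\rm hyp}(2g-2)$ whose trace field has degree at least $g-1$ comes from a regular polygon.

## 1. Introduction

A translation surface is *generic* if its $\mathrm{GL}_2^+(\mathbb R)$-orbit is dense in its stratum component. For a surface of area one, this is equivalent to density of the $\mathrm{SL}_2(\mathbb R)$-orbit in the area-one locus.

The component $\mathcal H^{\rm hyp}(2g-2)$ contains two classical Veech surfaces [Ve], [Mc]:
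$$
A_g=\bigl(y^2=x^{2g+1}-1,\ dx/y\bigr),\qquad B_g=\bigl(y^2=x(x^{2g}-1),\ dx/y\bigr).
$$
They are the double regular $(2g+1)$-gon and the regular $4g$-gon with opposite sides identified. Their trace fields are $\mathbb Q(\cos\frac{2\pi}{2g+1})$ and $\mathbb Q(\cos\frac{\pi}{2g})$.

### Previously known results

- Nguyen [Ng] gave a sufficient condition for a surface in $\mathcal H^{\rm hyp}(4)$ to be generic, in terms of a parallelogram decomposition. He used it to construct generic surfaces with quadratic coordinates, and generic Thurston–Veech surfaces.
- Nguyen and Wright [NW] proved that every surface in $\mathcal H^{\rm hyp}(4)$ is generic or Veech. Apisa [Ap] classified the orbit closures of dimension greater than three in all hyperelliptic components.
- By [NW] and Matheus–Wright [MW], $\mathcal H^{\rm hyp}(4)$ contains only finitely many non-arithmetic closed orbits. That proof is not effective.
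- Bainbridge, Habegger and Möller [BHM] proved finiteness effectively for cubic trace fields, with bounds too large to yield a list. Bainbridge and Möller [BM, Example 14.4] conjectured that the heptagon gives the only cubic example.
- Lee [L1] recently proved that for $g\ge5$, a Veech surface in $\mathcal H^{\rm hyp}(2g-2)$ with trace field of degree exactly $g$ lies in the orbit of $A_g$ or $B_g$. That classification does not cover $g=3,4$, or trace fields of smaller degree. For the components $\mathcal H^{\rm hyp}(g-1,g-1)$, see Winsor [Wi] and Lee [L2].

### New results

**Theorem A.** *A surface in $\mathcal H^{\rm hyp}(4)$ is generic if and only if none of the following holds:*

1. *its periods form a lattice in $\mathbb C$, that is, it covers a torus;*
2. *it lies in the $\mathrm{GL}_2^+(\mathbb R)$-orbit of the double regular heptagon;*
3. *it lies in the $\mathrm{GL}_2^+(\mathbb R)$-orbit of the regular 12-gon.*

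*In particular, $\mathcal H^{\rm hyp}(4)$ contains exactly two non-arithmetic closed orbits.*

This replaces the sufficient condition of [Ng] by an explicit necessary and sufficient one. It proves the Bainbridge–Möller conjecture and also settles the case of quadratic trace fields. It follows from [NW] and a theorem valid in every genus $g\geq 3$.

**Theorem B.** *Let $g\ge3$. Every Veech surface in $\mathcal H^{\rm hyp}(2g-2)$ whose trace field has degree at least $g-1$ lies in the orbit of $A_g$ or $B_g$. The complete list is:*

- *degree $g$: $A_g$ with $2g+1$ prime, and $B_g$ with $g$ a power of two;*
- *degree $g-1$: $A_4$, and $B_g$ with $g$ an odd prime.*

The case of degree $g$ with $g\ge5$ is Lee's theorem, which we do not use. The other cases are new. Theorem B is in turn a consequence of the following statement, which puts no condition on the degree of the trace field beyond non-arithmeticity. The terminology is recalled in §2.

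**Theorem C.** *Let $g\ge3$, and let $(X,\omega)\in\mathcal H^{\rm hyp}(2g-2)$ be a non-arithmetic Veech surface. Suppose that, over a finite cover of its Teichmüller curve, the real variation of Hodge structure has a rank two summand with Lyapunov exponent $\frac{2g-3}{2g-1}$. Then $(X,\omega)$ lies in the orbit of $A_g$ or $B_g$.*

### Method

Write the family over the Teichmüller curve locally as $y^2=\prod_i(x-e_i(t))$. As in [BHM] and [L1], the Harder–Narasimhan filtration of Yu and Zuo locates the zeros of the holomorphic form in the given summand. Those papers then study the cusps. We work at an interior point instead.

We show that the points $(e_i,e_i')$ lie on a conic (§4). At a zero of the Higgs field of a Galois conjugate summand, the two branch points of this conic over the $x$-line collide. A local analysis of the collision shows that the fibre at that point is $A_g$ or $B_g$ (§§5–6). No computer calculation is used.

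## 2. Input from Hodge theory

Let $(X,\omega)\in\mathcal H^{\rm hyp}(2g-2)$ be a Veech surface. Let $C=\mathbb H/\Gamma$ be a finite cover of its Teichmüller curve, with $\Gamma$ torsion free. We choose it to carry the family of curves, with unipotent monodromy around the cusps. Write $\overline C=C\cup\Delta$ and $\chi=\deg\Omega^1_{\overline C}(\log\Delta)>0$.

Let $H$ be the bundle of first cohomology groups of the fibres. It has the Gauss–Manin connection $\nabla$ and the flat symplectic form $\langle\,,\rangle$. Let $E$ be the Hodge bundle, extended to $\overline C$ by stable forms.

A *summand* is a real sub-variation of Hodge structure $V\subset H$. We then have $H=V\oplus V^\perp$, and $E$ splits accordingly. If $V$ has rank two, let $L_V\subset E$ be its Hodge line bundle. Its Lyapunov exponent is $2\deg L_V/\chi$ [BoM], and the reader may take this as the definition.

We use two published results.

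**(M)** (Möller [Mö, §2].) Let $r$ be the degree of the trace field, which is totally real. Then $H=V_1\oplus\dots\oplus V_r\oplus M$ is a direct sum of summands. Here $V_1$ is spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$, and $V_2,\dots,V_r$ are the Galois conjugates of the local system $V_1$.

**(YZ)** (Yu–Zuo [YZ, Theorem 1.2 and §3].) Let $E_k\subset E$ be the rank $k$ subbundle of forms vanishing to order at least $2g-2k$ at the zero of $\omega$. Then $0=E_0\subset E_1\subset\dots\subset E_g=E$ is the Harder–Narasimhan filtration, and
$$
\deg(E_k/E_{k-1})=\frac{2g+1-2k}{2g-1}\cdot\frac\chi2 .
$$

The Harder–Narasimhan filtration of a direct sum, indexed by slope, is the direct sum of the filtrations. So for every rank two summand $V$ there is an integer $k$, which we call its *level*, such that
$$
E_{k-1}\subset V^\perp,\qquad E_k=E_{k-1}\oplus L_V. \tag{2.1}
$$
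This observation is from [BHM, §4]. The only summand of level $1$ is $V_1$. The hypothesis of Theorem C says that there is a summand of level $2$.

The *Higgs field* $\kappa_V$ is the section of $L_V^{-2}\otimes\Omega^1_{\overline C}(\log\Delta)$ given on a local generator $\zeta$ of $L_V$ by $\langle\zeta,\nabla\zeta\rangle$. At a point of $C$, it vanishes exactly when $\zeta$ and $\nabla\zeta$ are linearly dependent.

**Lemma 2.1.**

1. *For every rank two summand $V$, we have $\kappa_V\not\equiv0$.*
2. *$\kappa_{V_1}$ has no zeros.*
3. *If $V'\ne V_1$ is a Galois conjugate of $V_1$, then $\kappa_{V'}$ has a zero in $C$.*

*Proof.* If $\kappa_V\equiv0$, then $\nabla$ preserves $L_V$. Its residues on $L_V$ are nilpotent, hence zero. So $\deg L_V=0$, contradicting (YZ).

It follows that, for $V$ of level $k$, the section $\kappa_V$ has
$$\chi-2\deg L_V=\frac{2k-2}{2g-1}\,\chi$$
zeros on $\overline C$. This proves (2), and shows that $\kappa_{V'}$ has a zero on $\overline C$.

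The monodromy of $V_1$ at each cusp is a nontrivial unipotent matrix, so the same is true for $V'$. In a local coordinate $q$ at the cusp, the period map of $V'$ is therefore $\tau=c\log q+(\text{holomorphic})$ with $c\neq0$. In the corresponding frame $\kappa_{V'}$ is a nonzero constant multiple of $d\tau$, which generates $\Omega^1_{\overline C}(\log\Delta)$. So the zero is not a cusp. ∎

## 3. The Gauss–Manin connection in terms of branch points

Put $n=2g+1$. Consider any holomorphic family of smooth curves
$$
y^2=\prod_{i=1}^n\bigl(x-e_i(t)\bigr),\qquad \omega=\frac{dx}{y}.
$$
Write $e=(e_i)$, $v=de/dt$ and $\mathbf 1=(1,\dots,1)$. **Products of vectors in $\mathbb C^n$ are taken coordinatewise.** We write $\nabla$ for $\nabla_{d/dt}$.

Let $\eta_i$ be the cohomology class of the differential of the second kind $\partial\omega/\partial e_i=\omega/(2(x-e_i))$. Define
$$
\Phi:\mathbb C^n\to H,\qquad \Phi(w)=\sum_i w_i\eta_i .
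$$
Then $\Phi(v)=\nabla\omega$. Since $d(x^j/y)$ is exact, we have
$$
\Phi(e^j)=\Bigl(jx^{j-1}-\frac12\sum_i\frac{x^j-e_i^j}{x-e_i}\Bigr)\omega .
$$
Thus $\Phi(\mathbf 1)=0$, and for $j\ge1$,
$$
\Phi(e^j)=\Bigl(\bigl(j-\tfrac n2\bigr)x^{j-1}+\text{lower powers of }x\Bigr)\omega. \tag{3.1}
$$
The classes $x^{j-1}\omega$ with $1\le j\le 2g$ form a basis of $H$, and $n$ is odd. So $\Phi$ is onto, with kernel $\mathbb C\mathbf 1$. For $k\le g$, the classes $\Phi(e),\dots,\Phi(e^k)$ form a basis of $E_k$.

**Lemma 3.1.** *For a holomorphic vector function $w(t)$ we have $\nabla\Phi(w)=\Phi(Dw)$, where*
$$
(Dw)_i=\frac{dw_i}{dt}-\frac12\sum_{j\ne i}\frac{(w_i-w_j)(v_i-v_j)}{e_i-e_j}. \tag{3.2}
$$
*Moreover $D\mathbf 1=0$, and*
$$
D(ew)=e\,Dw+vw-\tfrac12\Bigl(\sum_jw_j\Bigr)v+\tfrac12\Bigl(\sum_jw_jv_j\Bigr)\mathbf 1. \tag{3.3}
$$

*Proof.* Let $\eta_{ij}$ be the class of $\partial^2\omega/\partial e_i\partial e_j$. Partial fractions give the classical Euler–Poisson–Darboux equations
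$$\eta_{ij}=\frac{\eta_i-\eta_j}{2(e_i-e_j)}\qquad(i\ne j).$$
Differentiating $\sum_j\eta_j=0$ gives $\sum_j\eta_{ij}=0$. Hence
$$
\sum_{i,j}w_iv_j\eta_{ij}=-\sum_{i<j}(w_i-w_j)(v_i-v_j)\,\eta_{ij},
$$
and (3.2) follows. For (3.3), substitute $e_iw_i-e_jw_j=e_i(w_i-w_j)+(e_i-e_j)w_j$ in (3.2). ∎

Let $\mathcal O$ be the ring of holomorphic germs at $t=0$. Let $M_k$ be the $\mathcal O$-module spanned by
$$
\mathbf 1,e,\dots,e^k\quad\text{and}\quad v,ev,\dots,e^{k-1}v .
$$
In particular $M_0=\mathcal O\mathbf 1$. Induction using (3.3) gives
$$
D(e^j)\equiv\bigl(j-\tfrac n2\bigr)e^{j-1}v\pmod{M_{j-1}}\qquad(j\ge1). \tag{3.4}
$$
So $M_k$ is also spanned by $\mathbf 1$ and the vectors $e^j$, $D(e^j)$ for $1\le j\le k$.

## 4. The conic

From here to the end of §6, we assume the hypotheses of Theorem C.

Let $V$ be the summand of level $2$. Let $V'\neq V_1$ be a Galois conjugate of $V_1$; it may equal $V$. By Lemma 2.1, we can choose a local coordinate $t$ on $C$ such that $\kappa_{V'}$ vanishes at $t=0$. Near this point, write the family as in §3, with the zero of $\omega$ at $x=\infty$.

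We will prove that the fibre at $t=0$ is $A_g$ or $B_g$, up to scaling the form.

**Lemma 4.1.**

1. *The vectors $\mathbf 1,e,v$ form a frame of $\Phi^{-1}(V_1)$. In particular $DM_1\subset M_1$.*
2. *The vectors $\mathbf 1,e,v,e^2$ are linearly independent for every $t$, including $t=0$.*
3. *For small $t\ne0$, the vectors $\mathbf 1,e,v,e^2,ev$ are linearly independent, and $v^2$ lies in their span.*

*Proof.* By Lemma 2.1(2), $\omega$ and $\nabla\omega$ form a frame of the flat bundle $V_1$. This gives (1).

By (2.1) and (3.1), $\Phi(e^2)$ lies in $V_1\oplus V$, and its $V$-component $\zeta$ generates $L_V$. This gives (2).

The rank five bundle $W=\Phi^{-1}(V_1\oplus V)$ is stable under $D$. By (3.4) it contains $ev$, and the $V$-component of $\Phi(ev)$ is $(2-\frac n2)^{-1}\nabla\zeta$. Since $\kappa_V\not\equiv0$, the five vectors in (3) form a basis of $W$ for small $t\neq0$.

Finally, (3.3) gives
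$$
v^2\equiv D(ev)-e\,Dv\pmod{M_1}.
$$
Here $D(ev)\in W$, and $e\,Dv\in eM_1\subset W$. So $v^2\in W$. ∎

**Lemma 4.2.** *There are $\varepsilon,e_*\in\mathcal O$, and a polynomial $Q\in\mathcal O[x]$ of degree at most two, such that $\varepsilon(0)=0$, $\varepsilon\not\equiv0$, and*
$$
\varepsilon v_i^2+(e_i-e_*)v_i+Q(e_i)=0\qquad(1\le i\le n). \tag{4.1}
$$

*Proof.* By Lemma 4.1(3) and Cramer's rule, $v^2$ is a combination of $\mathbf 1,e,v,e^2,ev$ with meromorphic coefficients. We claim that some coefficient has a pole at $0$.

Suppose not, so that $v^2\in M_2$. Then $vM_k\subset M_{k+1}$ for all $k$. Also $M_{k+1}=M_k+eM_k$ for $k\geq1$. Starting from $DM_1\subset M_1$, formula (3.3) shows by induction that $DM_k\subset M_k$ for all $k\geq 1$.

Let $k$ be the level of $V'$, and let $\pi:H\to V'$ be the flat projection along $V'^\perp$. By (2.1), $\pi\Phi(e^j)=0$ for $j<k$, and $\zeta=\pi\Phi(e^k)$ generates $L_{V'}$. By the remark after (3.4),
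$$\pi\Phi(M_k)=\mathcal O\zeta+\mathcal O\nabla\zeta .$$
This module is stable under $\nabla$, so $\nabla^2\zeta=f_1\nabla\zeta+f_0\zeta$ with $f_0,f_1\in\mathcal O$. Therefore $\kappa=\langle\zeta,\nabla\zeta\rangle$ satisfies $d\kappa/dt=f_1\kappa$. Since $\kappa(0)=0$, we get $\kappa\equiv0$, contradicting Lemma 2.1(1). This proves the claim.

Multiply the relation by the least power of $t$ that makes all its coefficients holomorphic. At $t=0$ we obtain a nontrivial relation that does not involve $v^2$. By Lemma 4.1(2), it involves $ev$. Dividing by the coefficient of $ev$ gives (4.1). ∎

## 5. Coordinates on the conic

Put $z_i=2\varepsilon v_i+e_i-e_*$. By (4.1), we have $z_i^2=(e_i-e_*)^2-4\varepsilon Q(e_i)$. Completing the square gives
$$
z_i^2=\mu^2\bigl((e_i-x_*)^2-4d\bigr), \tag{5.1}
$$
where $\mu,x_*,d\in\mathcal O$ satisfy $\mu(0)=1$, $x_*(0)=e_*(0)$ and $d(0)=0$. Define
$$
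\xi_i=e_i(0)-x_*(0)=z_i(0),\qquad J=\{i:\xi_i\ne0\},\qquad m=|J|.
$$
The $\xi_i$ are distinct. So either $m=n$, or $m=n-1$. In the second case we number the branch points so that $\xi_1=0$. Since $g\ge3$, we always have $m\ge6$.

**The germ $d$ is not identically zero.** Otherwise $z_i=\mu(e_i-x_*)$ for all $i\in J$, the sign being determined at $t=0$. For $t\ne0$ there would then be an affine function $\psi$ with $v_i=\psi(e_i)$ for all $i\ge2$. The resulting relation $(e-e_1\mathbf 1)(v-\psi(e))=0$ contradicts Lemma 4.1(3).

Let $\mathcal K$ be the field of germs of meromorphic functions of $t^{1/2}$ at $0$. Every element of $\mathcal K$ has a limit in $\mathbb P^1$ as $t\to0$. All limits and $O$-estimates below refer to $t\to0$.

Choose $\delta\in\mathcal K$ with $\delta^2=d$, and put
$$
c_i=\frac{e_i-x_*}{\delta},\qquad s_i=-\frac{z_i}{\mu\delta},\qquad u_i=\frac{c_i+s_i}2,\qquad \partial=-\frac{2\varepsilon}{\mu}\frac d{dt}.
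$$
By (5.1), $s_i^2=c_i^2-4$. Hence $c_i=c(u_i)$ and $s_i=s(u_i)$, where
$$
c(u)=u+u^{-1},\qquad s(u)=u-u^{-1}.
$$
The $c_i$ are distinct, so $u_i\ne u_j$ and $u_iu_j\ne1$ for $i\ne j$. Also $\delta/u_j=(e_j-x_*+z_j/\mu)/2$, so
$$
u_j\sim\delta/\xi_j\longrightarrow0\qquad(j\in J). \tag{5.2}
$$

Substituting $v_i=(z_i-e_i+e_*)/(2\varepsilon)$ into the derivative of $c_i$ gives
$$
\partial c_i=s_i+ac_i+b, \tag{5.3}
$$
with $a,b\in\mathcal K$ independent of $i$. Set
$$
\rho(u)=\frac{a\,c(u)+b}{s(u)}=-\frac{a(1+u^2)+bu}{1-u^2},\qquad r_\sigma=a+\frac{\sigma b}2\quad(\sigma=\pm1).
$$

Call an index $i$ *fixed* if $u_i\equiv\pm1$, and *moving* otherwise. Every index in $J$ is moving. If $u_i\equiv\sigma$, then (5.3) says that $r_\sigma=0$. If $i$ is moving, then (5.3) says that
$$
\partial u_i=u_i\bigl(1+\rho(u_i)\bigr). \tag{5.4}
$$

Write $K(u,w)=\dfrac{uw+1}{uw-1}$.

**Lemma 5.1.** *There are $\alpha,\beta,\gamma\in\mathcal K$ such that the rational function*
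$$
h(u)=\sum_{j=1}^nK(u,u_j)-\frac{c(u)\rho(u)}{s(u)}-\frac{\alpha+\beta c(u)}{s(u)}-\gamma \tag{5.5}
$$
*vanishes at $u_i$ for every moving index $i$.*

*Proof.* For $t\ne0$, the equation $y^2=\prod_i(x-c_i)$ describes the same family of curves, with $dx/y$ rescaled. Apply §3 to this equation, with the vector field $\partial$ in place of $d/dt$. Let $\widehat D$ be the resulting operator (3.2).

The preimage of $V_1$ now has the frame $\mathbf 1,(c_i),(\partial c_i)$. By (5.3), it also has the frame $\mathbf 1,(c_i),(s_i)$. Since $V_1$ is flat, applying $\widehat D$ to $\mathbf s=(s_i)$ gives a $\mathcal K$-linear combination of these three vectors.

Direct calculation gives, for $i\ne j$,
$$
\frac{s_i-s_j}{c_i-c_j}=K(u_i,u_j),\qquad (s_i-s_j)K(u_i,u_j)=2s_iK(u_i,u_j)-c_i-c_j .
$$
If $i$ is moving, the second identity also holds for $j=i$, and (5.4) gives $\partial s_i=c_i(1+\rho(u_i))$. So for moving $i$,
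$$
\begin{aligned}
(\widehat D\mathbf s)_i&=\partial s_i-\frac12\sum_{j\ne i}(s_i-s_j)\bigl(K(u_i,u_j)+a\bigr)\\
&=c_i\rho(u_i)-s_i\sum_{j=1}^nK(u_i,u_j)+\Bigl[c_i+\frac12\sum_{j=1}^n(c_i+c_j)-\frac a2\sum_{j=1}^n(s_i-s_j)\Bigr].
\end{aligned}
$$
Both the left side and the bracket are combinations of $1,c_i,s_i$ with coefficients independent of $i$. Dividing by $s_i$ proves the lemma. ∎

## 6. Proof of Theorem C

Let $\operatorname{ord}$ be the order of vanishing on $\mathcal K$, normalized so that $\operatorname{ord}\delta=1$. For $l\geq1$, consider the power sums
$$
p_l=\sum_{j\in J}u_j^l .
$$
By (5.2), $\operatorname{ord}p_l\ge l$, and
$$
p_l/\delta^l\longrightarrow\sum_{j\in J}\xi_j^{-l}. \tag{6.1}
$$
Our goal is to show that these limits vanish for $1\le l<m$.

The $p_l$ are not all zero, so $\nu=\min_l\operatorname{ord}p_l\geq 1$ is finite and is attained. Put
$$\eta=|\delta|^\nu,\qquad \Pi(u)=\sum_{l\ge1}p_lu^l .$$
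There is a constant $C_0$ with $|p_l|\le m(C_0|\delta|)^l$ for all $l$. Therefore
$$
\sum_{l>\nu}2^l|p_l|=o(\eta),\qquad \sum_{l\ge1}2^l|p_l|=O(\eta). \tag{6.2}
$$
On the disc $|u|\le2$ we have $\sum_{j\in J}K(u,u_j)=-m-2\Pi(u)$.

To clear the possible pole of $h$ at $1/u_1$, define
$$
\ell(u)=\begin{cases}1&\text{if }m=n,\\ 1-u_1u&\text{if }m=n-1\text{ and }u_1\text{ has a finite limit},\\ u-1/u_1&\text{if }m=n-1\text{ and }u_1\to\infty.\end{cases}
$$
In each case $\ell$ converges to a nonzero polynomial $\ell_0$. By (5.5),
$$
G(u):=(1-u^2)^2\ell(u)h(u)=B(u)-2(1-u^2)^2\ell(u)\Pi(u), \tag{6.3}
$$
where $B\in\mathcal K[u]$ has degree at most $4+(n-m)\le5$. For small $t\neq 0$, the function $G$ is holomorphic on $|u|\le2$. By Lemma 5.1 it vanishes at every moving $u_i$ in that disc.

### Step 1. The coefficients of $B$ are $O(\eta)$, and $G=O(\eta)$ uniformly on $|u|\le2$.

Choose six indices $j\in J$, and let $N(u)=\prod(u-u_j)$ be the product over these indices. Then $N\to u^6$.

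The polynomial $B$ has degree at most five. It agrees with $Y=2(1-u^2)^2\ell\,\Pi$ at the six distinct roots of $N$. Hermite's interpolation formula gives
$$
B(u)=\frac1{2\pi i}\oint_{|z|=2}\frac{Y(z)}{N(z)}\cdot\frac{N(z)-N(u)}{z-u}\,dz .
$$
Since $Y=O(\eta)$ by (6.2), both claims follow.

### Step 2. We have $a,b=O(\eta)$.

It suffices to show that $r_\sigma=O(\eta)$ for $\sigma=\pm1$. The only term of (5.5) that can have a double pole at $\sigma$ is $-c\rho/s$. Since $(1-u^2)^2=u^2s(u)^2$, this gives
$$
G(\sigma)=-4\,\ell(\sigma)\,r_\sigma .
$$
If $\ell_0(\sigma)\ne0$, the claim follows from Step 1.

Otherwise $m=n-1$ and $u_1\to\sigma$. If the index $1$ is fixed, then $r_\sigma=0$. If it is moving, then $G(u_1)=0$. Step 1 and Cauchy's estimate then give $G(\sigma)=O(\eta\,|u_1-\sigma|)$. Since $|\ell(\sigma)|=|u_1-\sigma|\neq0$, we again get $r_\sigma=O(\eta)$.

### Step 3. Exactly one power sum dominates.

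By Step 2, $\rho=O(\eta)$ uniformly on compact subsets of $\mathbb P^1\setminus\{\pm1\}$. Moreover, its Taylor coefficients $\rho_0,\rho_1,\dots$ at $u=0$ are $O(\eta)$, uniformly in the index.

Since $\varepsilon(0)=0$, we can write $\partial=\varphi(t)\,t\,d/dt$ with $\varphi\in\mathcal O$. So for $f\in\mathcal K^*$, the limit of $\partial f/f$ is a fixed constant times $\operatorname{ord}f$. For $j\in J$ we have $\operatorname{ord}u_j=1$ by (5.2), and $\partial u_j/u_j\to1$ by (5.4). So the constant is $1$:
$$
\partial f/f\longrightarrow\operatorname{ord}f\qquad(f\in\mathcal K^*). \tag{6.4}
$$

By (5.4) and (6.2), for each fixed $l$,
$$
\partial p_l=l\,p_l+l\sum_{i\ge0}\rho_i\,p_{l+i}=l\,p_l+O(\eta^2).
$$
If $\operatorname{ord}p_l=\nu$, dividing by $p_l$ and using (6.4) gives $\nu=l$. Thus $\nu$ is a positive integer, which from now on we call $k$, and
$$
\operatorname{ord}p_k=k,\qquad \operatorname{ord}p_l>k\quad\text{for all }l\ne k. \tag{6.5}
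$$
Together with (6.2), this shows that $\Pi(u)/p_k\to u^k$ uniformly on $|u|\le2$.

### Step 4. If $m=n-1$, then $u_1\to\pm1$.

Otherwise the index $1$ is moving and $\rho(u_1)\to0$. Then (5.4) and (6.4) give $\operatorname{ord}u_1=1$. So $e_1-x_*=\delta(u_1+u_1^{-1})$ has a nonzero limit, contradicting $\xi_1=0$.

Replacing $\delta$ by $-\delta$ changes the sign of every $u_i$. So when $m=n-1$ we may assume that $u_1\to1$, and then $\ell_0=1-u$.

### Step 5. The limiting polynomial.

The coefficients of $B/p_k$ are bounded elements of $\mathcal K$, so they converge. Hence, uniformly on $|u|\le2$,
$$
\frac{G(u)}{p_k}\longrightarrow G_0(u)=B_0(u)-2u^k(1-u^2)^2\ell_0(u),\qquad \deg B_0\le4+(n-m). \tag{6.6}
$$
Comparing degrees shows that $G_0\neq0$. The function $G$ has $m$ distinct zeros tending to $0$. By Hurwitz's theorem,
$$
u^m\ \text{ divides }\ G_0. \tag{6.7}
$$

**We claim that $k\ge m$.** Suppose, for a contradiction, that $k<m$.

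*The case $m=n\ge7$.* Here $\deg B_0\le4$ and $u^k(1-u^2)^2=u^k-2u^{k+2}+u^{k+4}$. One of these three exponents lies between $5$ and $m-1$: take $k$ if $k\ge5$, take $k+2$ if $k\in\{3,4\}$, and take $k+4$ if $k\in\{1,2\}$. That monomial occurs in $G_0$, contradicting (6.7).

*The case $m=n-1\ge8$.* Here $\deg B_0\le5$, and
$$
(1-u^2)^2(1-u)=1-u-2u^2+2u^3+u^4-u^5 \tag{6.8}
$$
has no zero coefficient. So $u^{\max(k,6)}$ occurs in $G_0$, contradicting (6.7).

### Step 6. The remaining case: $n=7$ and $m=6$.

Here $1\le k\le5$. By (6.6) and (6.7), $G_0$ consists of the terms of degree at least six of $-2u^k(1-u^2)^2(1-u)$. Write $G_0=-2u^6T_k$. From (6.8) we read off:

| $k$ | $T_k(u)$ | $T_k(1)$ |
|---|---|---|
| 1 | $-1$ | $-1$ |
| 2 | $1-u$ | $0$ |
| 3 | $2+u-u^2$ | $2$ |
| 4 | $(1-u)(u^2-2)$ | $0$ |
| 5 | $-1-2u+2u^2+u^3-u^4$ | $-1$ |

In every case, $G_0$ has at most a simple zero at $u=1$.

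Suppose that the index $1$ is fixed, so that $u_1\equiv1$. Then $r_{+1}=0$, and $h$ has at most a simple pole at $1$. So $G=(1-u^2)^2(1-u)h$ has at least a double zero at $1$. The same is then true of $G_0$, which is impossible.

Hence the index $1$ is moving. Then $G(u_1)=0$, so $G_0(1)=0$. Thus $k\in\{2,4\}$ and $G_0=-2u^6(1-u)R(u)$, where $R=1$ if $k=2$ and $R=u^2-2$ if $k=4$.

Let $\theta_1=\log u_1\in\mathcal K^*$, with the branch chosen so that $\theta_1\to0$. Put $r=r_{+1}$. We have
$$
K(\exp\theta,u_1)=\coth\frac{\theta+\theta_1}2,\qquad \rho(\exp\theta)=\frac{a\cosh\theta+b/2}{\sinh\theta}=\frac r\theta+O(\eta|\theta|) \tag{6.9}
$$
for $|\theta|\le\frac12$. In this disc, the function $h(\exp\theta)$ has

- a pole of order at most two at $0$, where the coefficient of $\theta^{-2}$ is $-r$;
- a simple pole at $-\theta_1$, with residue $2$;
- a zero at $\theta_1$;

and no other poles. Therefore
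$$
F(\theta)=\theta^2\,\frac{\theta+\theta_1}{\theta-\theta_1}\,h(\exp\theta)
$$
is holomorphic on $|\theta|\le\frac12$, and
$$
F(0)=r,\qquad F(-\theta_1)=-\theta_1. \tag{6.10}
$$

By (6.3) and (6.6), on the circle $|\theta|=\frac12$ the function $F/p_k$ converges uniformly to
$$
F_0(\theta)=-\frac{\theta^2}{2\sinh^2\theta}\,\exp(4\theta)\,R(\exp\theta).
$$
By the maximum principle, the convergence is uniform on the whole disc. We have $F_0(0)\ne0$, and
$$
\frac{F_0'(0)}{F_0(0)}=4+\frac{R'(1)}{R(1)}=6-k .
$$

The second equation in (6.10) gives $\theta_1\sim-F_0(0)\,p_k$. So $\operatorname{ord}\theta_1=k$, and (6.4) yields
$$\partial\theta_1/\theta_1\longrightarrow k.$$
On the other hand, (5.4), (6.9) and (6.10) give
$$
\partial\theta_1=1+\frac r{\theta_1}+O(\eta^2)=\frac{F(0)-F(-\theta_1)}{\theta_1}+O(\eta^2)=F_0'(0)\,p_k+o(\eta).
$$
Hence
$$\partial\theta_1/\theta_1\longrightarrow-F_0'(0)/F_0(0)=k-6.$$
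The two limits differ. This contradiction completes the proof that $k\ge m$.

### Step 7. Conclusion.

For $1\le l<m$, (6.5) gives $\operatorname{ord}p_l>k>l$. So by (6.1),
$$
\sum_{j\in J}\xi_j^{-l}=0\qquad(1\le l<m).
$$
By Newton's identities, the numbers $\xi_j^{-1}$ with $j\in J$ are the $m$-th roots of a nonzero constant. The same is then true of the $\xi_j$.

After translating and scaling $x$, the fibre at $t=0$ is therefore $y^2=x^{2g+1}-1$ if $m=n$, and $y^2=x(x^{2g}-1)$ if $m=n-1$. The generating form is a multiple of $dx/y$. So the orbit of $(X,\omega)$ contains $A_g$ or $B_g$. This proves Theorem C. ∎

## 7. Proofs of Theorems A and B

**Proof of Theorem B.** The trace field has degree $r\ge g-1\ge2$, so the surface is non-arithmetic. In (M), the summand $M$ has rank $0$ or $2$. Hence $H$ is a direct sum of $g$ rank two summands, and $E$ is the direct sum of their Hodge line bundles. The degrees of these line bundles are the Harder–Narasimhan slopes of $E$. By (YZ), one of the summands has Lyapunov exponent $\frac{2g-3}{2g-1}$, so Theorem C applies.

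It remains to check the list. The trace fields of $A_g$ and $B_g$ have degrees $\phi(2g+1)/2$ and $\phi(2g)$, where $\phi$ is Euler's function.

- The first equals $g$ exactly when $2g+1$ is prime. It equals $g-1$ exactly when precisely three residues modulo $2g+1$ are non-units, that is, when $2g+1=9$.
- The second equals $g$ exactly when $g$ is a power of two. It is even, so it can equal $g-1$ only for odd $g$. In that case $\phi(2g)=\phi(g)$, which equals $g-1$ exactly when $g$ is prime. ∎

**Proof of Theorem A.** By [NW], a surface in $\mathcal H^{\rm hyp}(4)$ that is not generic is a Veech surface. If its trace field is $\mathbb Q$, it covers a torus, by Gutkin–Judge [GJ]. Otherwise the trace field has degree at least $2=g-1$. By Theorem B, the surface then lies in the orbit of $A_3$ or $B_3$.

Conversely, a torus cover in $\mathcal H(4)$ is branched over a single point, so it is a Veech surface [GJ]. So are $A_3$ and $B_3$. All these surfaces have closed orbits, and therefore are not generic. The orbits of $A_3$ and $B_3$ are distinct and non-arithmetic, because their trace fields are $\mathbb Q(\cos\frac{2\pi}7)$ and $\mathbb Q(\sqrt3)$. ∎

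We end with a consequence for the two kinds of examples constructed in [Ng].

**Corollary.** *A surface in $\mathcal H^{\rm hyp}(4)$ is generic in each of the following cases.*

1. *Its periods do not form a lattice, and their coordinates lie in a subfield of $\mathbb R$ that contains neither $\sqrt3$ nor $\cos\frac{2\pi}7$.*
2. *Its Veech group contains an element whose trace lies in neither $\mathbb Q(\sqrt3)$ nor $\mathbb Q(\cos\frac{2\pi}7)$.*

*Proof.* The Veech group preserves the group of periods. So any field containing the coordinates of the periods contains the trace field. Both statements now follow from Theorem A, since the three exceptional classes have trace fields $\mathbb Q$, $\mathbb Q(\cos\frac{2\pi}7)$ and $\mathbb Q(\sqrt3)$. ∎

## References

- **[Ap]** P. Apisa, *$\mathrm{GL}_2\mathbb R$ orbit closures in hyperelliptic components of strata*, Duke Math. J. 167 (2018).
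- **[BHM]** M. Bainbridge, P. Habegger, M. Möller, *Teichmüller curves in genus three and just likely intersections in $\mathbf G_m^n\times\mathbf G_a^n$*, Publ. Math. IHÉS 124 (2016); arXiv:1410.6835.
- **[BM]** M. Bainbridge, M. Möller, *The Deligne–Mumford compactification of the real multiplication locus and Teichmüller curves in genus 3*, Acta Math. 208 (2012); arXiv:0911.4677.
- **[BoM]** I. Bouw, M. Möller, *Teichmüller curves, triangle groups, and Lyapunov exponents*, Ann. of Math. 172 (2010).
- **[GJ]** E. Gutkin, C. Judge, *Affine mappings of translation surfaces: geometry and arithmetic*, Duke Math. J. 103 (2000).
- **[L1]** M. Lee, *Algebraically primitive Teichmüller curves in $\Omega\mathcal M_g(2g-2)^{\rm hyp}$*, arXiv:2609.26903.
- **[L2]** M. Lee, *Complete classification of algebraically primitive Teichmüller curves in $\Omega\mathcal M_g(g-1,g-1)^{\rm hyp}$*, arXiv:2609.24587.
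- **[MW]** C. Matheus, A. Wright, *Hodge–Teichmüller planes and finiteness results for Teichmüller curves*, Duke Math. J. 164 (2015).
- **[Mc]** C. McMullen, *Billiards and Teichmüller curves*, Bull. Amer. Math. Soc. 60 (2023).
- **[Mö]** M. Möller, *Variations of Hodge structures of a Teichmüller curve*, J. Amer. Math. Soc. 19 (2006); arXiv:math/0401290.
- **[Ng]** D.-M. Nguyen, *Parallelogram decompositions and generic surfaces in $\mathcal H^{\rm hyp}(4)$*, Geom. Topol. 15 (2011).
- **[NW]** D.-M. Nguyen, A. Wright, *Non-Veech surfaces in $\mathcal H^{\rm hyp}(4)$ are generic*, Geom. Funct. Anal. 24 (2014); arXiv:1306.4922.
- **[Ve]** W. Veech, *Teichmüller curves in moduli space, Eisenstein series and an application to triangular billiards*, Invent. Math. 97 (1989); *The billiard in a regular polygon*, Geom. Funct. Anal. 2 (1992).
- **[Wi]** K. Winsor, *Uniqueness of the Veech 14-gon*, arXiv:2210.09702.
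- **[YZ]** F. Yu, K. Zuo, *Weierstrass filtration on Teichmüller curves and Lyapunov exponents*, J. Mod. Dyn. 7 (2013); arXiv:1203.6053.

Section and statement numbers in citations refer to the arXiv versions.
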